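\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\lh}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Entropy selects the face-centred cubic lattice]{Vibrational entropy selects the face-centred cubic lattice among close packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
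\subsection{Statement of results}

Consider $N$ particles in $\R^3$, with the energy
$$H_N=\sum_{i<j}V(|\bx_i-\bx_j|).$$
We assume that the potential $V:[0,\infty)\to\R\cup\{+\infty\}$ is lower semicontinuous and has the following properties.

\smallskip
{\bf (V1)} $V=+\infty$ on $[0,0.98)$ and $V=0$ on $[1.02,\infty)$.

{\bf (V2)} $V(r)>V(1)=-1$ for $r\neq1$, $V$ is $C^2$ near $1$, and $\kappa=V''(1)>0$.
\smallskip

All the close packings obtained by stacking triangular layers are ground states of this system. There are uncountably many of them, among which the face-centred cubic lattice (fcc) and the hexagonal close packing (hcp). We want to know which ones are seen at low temperature.

Fix a density $0<\rho<\sqrt2$ and a cube $\Lambda_N$ of volume $N/\rho$. Let $\mathbb E_{N,\beta}$ be the expectation for the Gibbs measure on $\Lambda_N^N$, whose partition function is
$$Z_{N,\beta}=\frac1{N!}\int_{\Lambda_N^N}e^{-\beta H_N}\,d\bx_1\cdots d\bx_N .$$
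Two subsets of $\R^3$ are {\em $\eta$-close in $U$} if every point of either set that lies in $U$ is within distance $\eta$ of the other set. A particle is {\em $(R,\eta)$-cubic} if, in the ball of radius $R$ around it, the configuration is $\eta$-close to an isometric copy of the fcc lattice of minimal distance $1$.

\begin{theo}\label{t:main}
Assume (V1) and (V2). For all $R,\eta>0$,
$$\lim_{\beta\to\infty}\ \limsup_{N\to\infty}\ \frac1N\,\mathbb E_{N,\beta}\,\#\{i:\ \bx_i\text{ is not $(R,\eta)$-cubic}\}=0 .$$
\end{theo}

Let $f_0$ be the mean over the Brillouin zone of $\log\det\sum_{\bb}(1-\cos \mathbf k\cdot \bb)\,\bb\bb^T$, where $\bb$ runs over the twelve shortest vectors of the fcc lattice.

\begin{theo}\label{t:free}
Under the same assumptions,
$$\lim_{\beta\to\infty}\ \limsup_{N\to\infty}\ \Big|\frac1N\log Z_{N,\beta}-6\beta-\frac32\log\frac{2\pi}{\beta\kappa}+\frac{f_0}2\Big|=0 .$$
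\end{theo}

Both results rest on an inequality between determinants, which contains no parameter. For a subset $T$ of a close packing $\B$, let $Q_T$ be the operator on $\ell^2(T,\R^3)$ with quadratic form
$$Q_T(\bu)=\sum_{\{\bx,\by\}\subset T,\ |\bx-\by|=1}\big((\bx-\by)\cdot(\bu_\bx-\bu_\by)\big)^2 .$$
For $\lambda>0$, let $g_\lambda(\bx)$ be the trace of the diagonal block of $\log(Q_\B+\lambda)$ at $\bx$. It depends only on the layer of $\bx$. If $\B$ is periodic, let $f(\B)$ be the limit of the mean of $g_\lambda$ as $\lambda\to0$. Up to an additive constant, $-f(\B)/2$ is the vibrational entropy per site, and $f(\mathrm{fcc})=f_0$.

A layer is {\em hexagonal} if the two adjacent layers are mirror images of each other in it, and {\em cubic} otherwise. The fcc lattice is the packing with no hexagonal layer.

\begin{theo}\label{t:det}
If $\B$ is a periodic close packing with a proportion $\alpha$ of hexagonal layers, then
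$$f(\B)\geq f_0+10^{-4}\alpha .$$
More generally, fix $\lambda>0$. The sum of $g_\lambda$ over $n$ consecutive layers of any close packing, $j$ of which are hexagonal, is at least $nf_0+10^{-4}j-o(n)$, uniformly in the packing.
\end{theo}

\subsection{More details}

{\bf Ground states.} Call two particles neighbours if their distance is less than $1.02$. By (V1), two neighbours of a particle are seen from it under an angle larger than $57.4^\circ$. Among thirteen points of the sphere, two are at angular distance less than $57.2^\circ$ (Musin and Tarasov \cite{MT}). So a particle has at most twelve neighbours, and
\begin{equation}\label{e:excess}
\E:=H_N+6N=\sum_i\E_i,\qquad
\E_i=\frac{12-\deg i}2+\frac12\sum_{j\sim i}\big(V(|\bx_i-\bx_j|)+1\big)\geq0 .
\end{equation}
The configurations where all the $\E_i$ vanish are described by the following theorem.

\begin{theo}[Hales \cite{Ha}]\label{t:hales}
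A nonempty subset of $\R^3$ with minimal distance $1$, in which every point is at distance $1$ from twelve others, is a close packing made of triangular layers.
\end{theo}

{\bf Low temperature.} The choice of a stacking carries no entropy per particle, so the selection is made by the determinant of the hessian. To show this in infinite volume we apply the Laplace method on large blocks, with a regularized hessian. Anantharaman \cite{An} used this technique for Gibbs measures on paths, and proved under non-degeneracy assumptions that their zero-temperature limits maximize the entropy minus one half of the logarithm of the determinant per unit time. Here we also have to deal with defects, and with the rigid motions of the blocks.

{\bf Comparison of the stackings.} A Fourier transform along the layers turns $Q_\B$ into a family of Jacobi matrices with $3\times3$ blocks. One cannot compare the stackings wave vector by wave vector: near the corners of the Brillouin zone, hcp has a smaller determinant than fcc. Moreover, the layers interact over long distances through the long waves.

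We first confine the Schur complements of all half-crystals, whatever their stacking, to one explicit interval of matrices. This uses the classical monotonicity of Riccati recursions (see \cite{Bo}). We then remove a hexagonal layer in two ways. One is to reverse the stacking on one side of it. The other is to double each half of the crystal by a reflection, as in the method of reflection positivity \cite{FILS}, although the reflection is not positive here. The average of the two operations lowers the logarithm of the determinant by at least $10^{-4}$, once integrated over the wave vector.

This last bound is reduced to inequalities between explicit algebraic functions of one variable on $22$ intervals. They are checked by evaluating monotone functions at the endpoints, and the resulting bounds are tabulated.

\begin{rem}
Theorem \ref{t:main} describes the limit $\beta\to\infty$, taken after the thermodynamic limit. It does not give long-range order at a fixed temperature, and it does not cover hard spheres without attraction. The constant $10^{-4}$ is not optimal: numerically, $f(\mathrm{hcp})-f_0\simeq 2.95\cdot10^{-3}$ \cite{El}.
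\end{rem}

{\bf Earlier work.} The comparison of the entropies of fcc and hcp goes back to Stillinger, Salsburg and Kornegay \cite{SSK} for hard spheres, and to Hoover \cite{Ho} for harmonic crystals. The closest work to ours is that of Elser \cite{El}. He considers hard spheres with a narrow quadratic well, and computes numerically the harmonic entropies of these two packings. Mau and Huse \cite{MH} conclude from simulations of hard spheres that fcc has the largest entropy of all stackings. Robles-Navarro, Cooper, Travesset and Schwerdtfeger \cite{RCTS} reach the same conclusion by computations on periodic Lennard-Jones packings. We know of no earlier proof of an inequality valid for all stackings, or of the selection of a stacking by a Gibbs measure for which they all have the same energy.

At zero temperature, Flatley and Theil \cite{FT} prove fcc crystallization for potentials with a three-body term, for which fcc is already favoured by the energy. In another model, Chen and Ran \cite{CR} show that hexagonal stacking maximizes the number of proton configurations of ice.

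\section{Proof of the results}

We begin with two geometric lemmas. If $\square$ is a cube of side $L$, then $\square^*$ is the concentric cube of side $5L$.

\begin{lem}\label{l:compact}
For all $L,\delta>0$ there are $R_1,\eta_1>0$ with the following property. If $\square$ contains a particle, and $\E_i\leq\eta_1$ for all the particles within distance $R_1$ of $\square$, then the configuration is $\delta$-close in $\square^*$ to a close packing.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $R_1\to\infty$ and $\eta_1\to0$. Because of the hard core, a subsequence converges locally to a nonempty set. By \eqref{e:excess}, (V2) and semicontinuity, each point of the limit has twelve points at distance $1$ and none closer. Theorem \ref{t:hales} gives a contradiction.
\end{proof}

A close packing is the vertex set of a face-to-face tiling by regular tetrahedra and octahedra. For an open cube $U$, let $T(U)$ be the set of vertices of the tiles that meet $U$. A displacement $\bu$ is {\em normalized} on a face $(\bx_1,\bx_2,\bx_3)$ if $\bu_{\bx_1}=0$, $\bu_{\bx_2}$ is parallel to $\bx_2-\bx_1$, and $\bu_{\bx_3}$ is parallel to the face.

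\begin{lem}\label{l:korn}
Let $U$ have side $L\geq1$. Every $\bu:T(U)\to\R^3$ satisfies $\|\bu-\mathbf r\|^2\leq CL^7Q_{T(U)}(\bu)$ for some infinitesimal rigid motion $\mathbf r$. If $\bu$ is normalized on a face of a tile that meets $U$, one can take $\mathbf r=0$.
\end{lem}

\begin{proof}
Put $Q=Q_{T(U)}(\bu)$. Both tiles are infinitesimally rigid, so on each tile $\bu$ is within $C\sqrt Q$ of a rigid motion. The motions of two tiles with a common face differ by at most $CL\sqrt Q$ on $T(U)$. Following a generic segment in $U$, one joins any two tiles by a chain of $O(L)$ tiles. Hence $|\bu-\mathbf r|\leq CL^2\sqrt Q$ at each site, where $\mathbf r$ is the motion of any one tile. If $\bu$ is normalized on a face of this tile, then $|\mathbf r|\leq CL\sqrt Q$.
\end{proof}

\subsection{Proof for the particle system}

In this part we admit Theorem \ref{t:det}, and prove Theorems \ref{t:main} and \ref{t:free}. An {\em $L$-block} is a subset $T$ of a close packing $\B$ that differs from $\B\cap\square$ only within distance $1$ of the boundary of a cube $\square$ of side $L$. We denote by $\lh(T)$ the number of its sites that lie in hexagonal layers.

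\begin{lem}\label{l:block}
Uniformly over $L$-blocks,
$$\log\det(Q_T+L^{-8})\geq f_0|T|+10^{-4}\lh(T)-o(L^3).$$
\end{lem}

\begin{proof}
Fix $\lambda>0$. The operators $Q_T$ and $Q_\B$ are nonnegative, uniformly bounded and of range $1$. Approximating $\log(\cdot+\lambda)$ by polynomials, we get
\begin{equation}\label{e:local}
\log\det(Q_T+\lambda)=\sum_{\bx\in T}g_\lambda(\bx)+o(L^3).
\end{equation}
Up to $O(nL^2)$ sites, $T$ is a disjoint union of paths that visit $n$ consecutive layers once each. Theorem \ref{t:det}, with $n$ large, bounds \eqref{e:local} below by $f_0|T|+10^{-4}\lh(T)-o(L^3)$.

It remains to remove $\lambda$. For $1\leq l\leq\sqrt L$, the block contains $O(L^3/l^3)$ disjoint sets $T(U)$, with $U$ of side $l$, that cover all but $O(L^3/l)$ sites. By Lemma \ref{l:korn} and the min-max principle, $Q_T$ has $O(L^3/l)$ eigenvalues below $cl^{-7}$. So its counting function satisfies $\mathcal N(s)\leq CL^3(s^{1/7}+L^{-1/2})$, and
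\begin{align*}
\log\frac{\det(Q_T+\lambda)}{\det(Q_T+L^{-8})}
&=\int_0^\infty\mathcal N(s)\Big(\frac1{s+L^{-8}}-\frac1{s+\lambda}\Big)ds\\
&\leq CL^3\big(\lambda^{1/7}+L^{-1/2}\log L\big).
\end{align*}
We let $L\to\infty$, then $\lambda\to0$.
\end{proof}

Set $z_\beta=(2\pi/\beta\kappa)^{3/2}e^{-f_0/2}$. We shall use Taylor's formula, for a unit vector $\bb$:
\begin{equation}\label{e:taylor}
V(|\bb+\mathbf d|)+1=\tfrac\kappa2(\bb\cdot\mathbf d)^2+o(|\mathbf d|^2).
\end{equation}

{\bf Laplace method (lower bound).} Since $\rho<\sqrt2$, for large $N$ there is a block $T$ of $N$ fcc sites in $\Lambda_N$, at distance at least $1$ from the boundary. Fix $\lambda>0$. If all the coordinates of the displacement $\bu$ are at most $\delta=\delta(\lambda)$ in absolute value, then
$$\E\leq CN^{2/3}+\tfrac\kappa2\big(Q_T(\bu)+\lambda\|\bu\|^2\big).$$
For a centred Gaussian vector, the probability that all coordinates lie in $[-\delta,\delta]$ is at least the product of the individual probabilities (\v Sid\'ak \cite{Si}). Summing over the $N!$ labellings,
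$$e^{-6\beta N}Z_{N,\beta}\geq e^{-C\beta N^{2/3}}\Big(\frac{2\pi}{\beta\kappa}\Big)^{3N/2}
\frac{(1-2e^{-\beta\kappa\lambda\delta^2/2})^{3N}}{\det(Q_T+\lambda)^{1/2}} .$$
On the fcc lattice, $g_\lambda$ decreases to $f_0$. By \eqref{e:local}, for every $\eps>0$, if $\beta$ and then $N$ are large,
\begin{equation}\label{e:lower}
e^{-6\beta N}Z_{N,\beta}\geq z_\beta^Ne^{-\eps N}.
\end{equation}

{\bf Laplace method (upper bound).} We choose successively $\eps$ small, $L$ large, $\delta$ small, $\beta$ large and $N$ large. Tile $\R^3$ by cubes of side $L$. A cube is {\em good} if the configuration is $\delta$-close in $\square^*$ to a close packing, and {\em bad} if it is neither good nor empty. By Lemma \ref{l:compact}, the number $n_{\rm bad}$ of bad cubes is at most $C(L,\delta)\E$.

Let $\square$ be good, and let $\square'=\square-(L,0,0)$. Choose three mutually neighbouring particles in $\square'$, by a measurable rule that depends only on the particles of $\square'$. Move the close packing so that the displacement $\bu$ of the particles from their sites is normalized on the corresponding face. Then $|\bu|\leq CL\delta$ in $\square^*$, and the sites of the particles of $\square$ form an $L$-block $T_\square$.

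Given the particles of $\square'$, there are at most $e^{CL}$ possibilities for the packing in $\square^*$, since one of its faces is prescribed. Thus the pair $(T_\square,\lh(T_\square))$ belongs to a list of at most $e^{CL^2}$ elements, which depends only on the particles of $\square'$.

Apply Lemma \ref{l:korn} to the concentric cube $U$ of side $4L$. With \eqref{e:taylor}, for small $\delta$, it gives $\sum_{\bx_i\in\square^*}\E_i\geq cL^{-7}\|\bu\|^2_{T(U)}$. Write $\E=(1-2\eps)\E+\eps\E+\eps\E$. In the first term we keep the bonds inside good cubes and use \eqref{e:taylor}. In the second we use the bound just obtained, which absorbs the Taylor remainders. The third controls $n_{\rm bad}$. This yields, with $c_1=c_1(\eps,L,\delta)>0$,
$$\E\geq\frac{(1-2\eps)\kappa}2\sum_{\square\text{ good}}\Big(Q_{T_\square}(\bu)+L^{-8}\|\bu\|^2_{T_\square}\Big)+2c_1n_{\rm bad}.$$

Let $\mathcal D=\frac12 10^{-4}\sum_{\square\text{ good}}\lh(T_\square)+c_1\beta n_{\rm bad}$. Then $e^{-\beta\E+\mathcal D}\leq\prod_\square\Psi_\square$, where $\Psi_\square$ is $1$ if $\square$ is empty, $0$ if the hard core is violated in $\square$, and otherwise
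$$\Psi_\square=e^{-c_1\beta}+\sum_T\exp\Big(\tfrac12 10^{-4}\lh(T)-\tfrac12(1-2\eps)\beta\kappa\big(Q_T(\bu)+L^{-8}\|\bu\|^2\big)\Big).$$
The sum runs over the blocks of the list that match the particles of $\square$ within $CL\delta$. The function $\Psi_\square$ depends only on the particles of $\square$ and $\square'$. A Gaussian integration and Lemma \ref{l:block} give, whatever the particles of $\square'$,
\begin{align*}
\sum_{n\geq0}\frac{z_\beta^{-n}}{n!}\int_{\square^n}\Psi_\square
&\leq1+\beta^{CL^3}e^{-c_1\beta}+e^{CL^2}(1-2\eps)^{-CL^3}e^{o(L^3)}\\
&\leq e^{C\eps L^3}.
\end{align*}
We integrate over the $O(N/L^3)$ cubes that meet $\Lambda_N$, by decreasing first coordinate, and drop the constraint on the number of particles. We find
\begin{equation}\label{e:upper}
e^{-6\beta N}Z_{N,\beta}\ \mathbb E_{N,\beta}\,e^{\mathcal D}\leq z_\beta^Ne^{C\eps N},
\end{equation}
where $C$ does not depend on $\eps,L,\delta$.

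Since $\mathcal D\geq0$, Theorem \ref{t:free} follows from \eqref{e:lower} and \eqref{e:upper}. By Jensen's inequality, these bounds also give $\mathbb E_{N,\beta}\mathcal D\leq C\eps N$. Take $CL\delta<\eta$. A particle that is not $(R,\eta)$-cubic lies in a bad cube, or within distance $R+4$ of the boundary of its cube, or within distance $R+4$ of a site counted by some $\lh(T_\square)$. The expected proportion of these particles is at most
$$C(\eps,L,\delta)/\beta+C(R)/L+C(R)\eps .$$
This proves Theorem \ref{t:main}. \qed

\subsection{Comparison of the determinants}

We now prove Theorem \ref{t:det}. The letters $\lambda,\delta,\eta,R$ get new meanings below.

\smallskip
{\bf Reduction to dimension one.} Let $\bb_1,\bb_2,\bb_3$ be horizontal vectors of length $1/\sqrt3$ and of sum zero, and let $\mathbf n$ be vertical of length $\sqrt{2/3}$. The bonds from a layer to the next are either the three $\mathbf n+\bb_j$ or the three $\mathbf n-\bb_j$. A layer is hexagonal when the signs below and above it differ.

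We use the coordinates $v_j=(\mathbf n+\bb_j)\cdot\bu$. This change of variables has squared determinant $1/2$. It turns the horizontal mirror into the orthogonal reflection $J$ in the direction $e_0=(1,1,1)/\sqrt3$. Write $P^\sharp=J\bar PJ$. At the horizontal wave vector $\mathbf k$, with $z_j=e^{i\mathbf k\cdot\bb_j}$ and $D=\mathrm{diag}(z_1,z_2,z_3)$, the form $Q_\B$ becomes
\begin{equation}\label{e:chain}
\sum_n|U_nv^{n+1}-v^n|^2+(v^n)^*Wv^n,\qquad v^*Wv=\sum_{i<j}|z_i-z_j|^2|v_i-v_j|^2 .
\end{equation}
Here $U_n=D$ or $D^\sharp$ according to the sign. The diagonal blocks are $M=2+W$. We write $\langle\cdot\rangle$ for the mean over $\mathbf k$, under which $(z_1/z_3,z_2/z_3)$ is uniform on the torus.

A common phase of the $z_j$ can be absorbed in the $v^n$. So we take $t=\frac13\sum z_j$ in $(0,1)$, discarding a null set, and put
$$m=1-t^2,\qquad x=\sqrt m,\qquad De_0=te_0+y,\qquad y=c+is .$$
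The vectors $c,s$ lie in the real plane $e_0^\perp$. On this plane let
$$Y=cc^T+ss^T,\qquad X=m-Y,\qquad \omega=c\wedge s,\qquad Z=sc^T-cs^T=\omega\,\mathsf j,$$
where $\mathsf j$ is the rotation by a right angle. Then $\tr Y=m$, $XY=\omega^2$, $Zc=Xs$, $Zs=-Xc$ and $c\cdot Xc=s\cdot Xs=\omega^2$.

We write matrices in blocks $P_{00},P_{10},P_{11}$ along $e_0$ and $e_0^\perp$. Expanding \eqref{e:chain} gives $W=0\oplus(\frac92m+9Y)$. Also $D_{11}=t+\mathsf q(y)$, where $\mathsf q$ is a linear map into the traceless symmetric matrices, with $\mathsf q(v)v'=\mathsf q(v')v$ and $\mathsf q(v)^2=|v|^2/2$ for real $v$. The unitarity of $D$ yields $2t\,\mathsf q(c)=m/2-Y$. If $z_1z_2z_3=e^{i\vartheta}$, then $2|c|^2=1+t^2-2t\cos\vartheta$. Hence, with $\sigma=4\omega^2/m^2$,
\begin{equation}\label{e:sigma}
t^2|c|^2=\frac{m^2(1-\sigma)}8,\qquad 0\leq\sigma\leq\Sigma:=\frac{(1-t)(1+3t)}{(1+t)^2}.
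\end{equation}
We set $u=\sigma/\Sigma$ and $\tau=2t^2\Sigma/m$.

\smallskip
{\bf Notation.} A Hermitian matrix splits as $P=P^d+P^a+P^b+P^z$. Here $P^d=P_{00}\oplus\mathrm{Re}\,P_{11}$, and the other three parts carry $\mathrm{Re}\,P_{10}$, $i\,\mathrm{Im}\,P_{10}$ and $i\,\mathrm{Im}\,P_{11}$. The involution $\sharp$ changes the signs of $P^a,P^z$, and complex conjugation those of $P^b,P^z$.

For $K>0$ let $\|P\|_K^2=\frac12\tr\big((K^{-1}P)^2\big)$, which decreases when $K$ increases. If one of the two involutions fixes $K$ and changes the sign of $P$, the spectrum of $K^{-1}P$ is symmetric, so
\begin{equation}\label{e:odd}
\mathrm{spec}(K^{-1}P)=\{0,\pm\|P\|_K\},\qquad\det(K+P)=(1-\|P\|_K^2)\det K .
\end{equation}

{\bf An approximate half-crystal.} Eliminating one layer changes the Schur complement by the map $A\mapsto\bar D(M-A)^{-1}D$. We construct an approximate fixed point of this map. Define
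\begin{gather*}
\psi=\sqrt{232+729m},\qquad q=\frac{27}{\psi+31},\qquad k_0=2\sqrt{\frac{\psi+23}{\psi+31}},\\
k_1=\frac{k_0\psi}4,\qquad k_2=\frac32\sqrt{8+9m},\qquad h=1+\frac{xk_0}2,\qquad\gamma=1+\frac{9m}4-\frac{xk_2}2,\\
\ell=\frac{2\psi-8-27xk_0}{2\psi-8+27xk_0},\qquad p=\frac{\gamma-h\ell}m,\qquad\delta=\frac{mp}\gamma .
\end{gather*}
Then $\gamma+\gamma^{-1}=2+\frac92m$. The matrices
$$S_2=\begin{pmatrix}h&-qtx\\-qtx&1+\frac{27}4m+\frac12xk_1\end{pmatrix},\qquad
\Theta=\begin{pmatrix}t&x\\-x&t\end{pmatrix}$$
and $A_2=\mathrm{diag}(2,2+\frac{27}2m)-S_2$ satisfy
\begin{equation}\label{e:two}
\det S_2=1/\ell,\qquad\Theta^TS_2^{-1}\Theta=A_2 .
\end{equation}
Indeed, the equation $A_2=\ell\,\Theta^T\mathrm{adj}(S_2)\Theta$ reduces to the three identities
$$4+\tfrac{27}2m=\tfrac1{54}(\psi^2-16),\qquad k_0^2+\tfrac{32}{27}q=4,\qquad\tfrac{27}2m+4qt^2=\tfrac1{54}(\psi-4)^2 ,$$
and $\det S_2-\det A_2=xk_0(\psi+31)(\psi-4)/108=\ell^{-1}-\ell$. From $\Theta A_2=S_2^{-1}\Theta$, the last entry of $A_2$ is $\gamma':=h\ell+mq(1+\ell)$.

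Let $G^+$ be $S_2^{-1}$ in the orthonormal pair $(e_0,-y/x)$, and $\gamma$ on the orthogonal line. We have $\bar De_0=(t,\bar y)$ and $\bar Dy=(m,-t\bar y)$. By \eqref{e:two}, $A^+=\bar DG^+D$ is $A_2$ in the pair $(e_0,\bar y/x)$, and $\gamma$ on the orthogonal line. Put $A_0=\frac12(A^++A^{+\sharp})\geq0$. Its blocks are $2-h$, $-iqts$ and $(\gamma'Y+\gamma X)/m$, and
$$K:=M-2A_0^d=xk_0\oplus(k_1Y+k_2X)/x .$$
Finally let
$$\nu=\frac{\delta^2\Sigma}{4(1-\delta)},\qquad\chi=\frac1{1+\nu u},\qquad
G=\begin{pmatrix}G^+_{00}&iq\ell t\,s^T\\-iq\ell t\,s&\chi(\gamma-pY)\end{pmatrix},$$
and set $S=G^{-1}$, $A_*=\bar DGD$. Note that $S^\sharp=S$. Moreover $G>0$ by the proof below, and $G\leq\frac12(G^++G^{+\sharp})<1$.

\begin{lem}\label{l:exact}
Let
\begin{gather*}
p'=\chi p-\tfrac12q\ell,\qquad\mu=\tfrac14q\ell m-(1-\chi)h\ell,\qquad\lambda=q(1+\ell)-\mu,\\
\zeta=(2-\tfrac32m)p'-\lambda,\qquad B=\tfrac m2Y-2\omega^2-4t^2cc^T .
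\end{gather*}
Then $A_*=A_0+O+R$, where $O^\sharp=-O$, $R^\sharp=R$ and
\begin{gather*}
O_{10}=t(\lambda+p'X)c,\qquad O_{11}=i\zeta Z,\\
R_{00}=\chi p(2-\delta)\omega^2+2q\ell t^2|c|^2,\qquad R_{10}=it(3p'X+\mu)s,\\
R_{11}=p'B-\tfrac14q\ell mY-(1-\chi)\big(\gamma-(h\ell+p)Y\big).
\end{gather*}
With $\tilde s=(1-pX/\gamma)s$ and $\eta=\ell q^2t^2(|c|^2+\delta\omega^2/m)$, the matrix $S'=S-M+A_0$ has blocks
$$S'_{00}=-\frac{h\eta}{1+\eta},\qquad S'_{10}=iqt\Big(\frac{\tilde s}{1+\eta}-s\Big),\qquad
S'_{11}=\frac{q^2t^2}h\Big(\frac{\tilde s\tilde s^T}{1+\eta}-Y\Big).$$
\end{lem}

\begin{proof}
Let $C=ce_0^T+e_0c^T$. Then
$$G-G^+=q\ell t\,C+\chi p\,(0\oplus iZ)-(1-\chi)(0\oplus G^+_{11}).$$
We have $G^+_{11}=\gamma-pyy^*$, $iZ=yc^T+cy^*-2cc^T$ and $\bar Dc=(\bar y\cdot c,\ tc+\mathsf q(c)\bar y)$. With $2t\,\mathsf q(c)=m/2-Y$ and $\mathsf q(c)^2=|c|^2/2$, we find the following blocks for $\bar DPD$:
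{\small
$$\begin{array}{c|ccc}
P&00&10&11\\ \hline
C&2t|c|^2&(1-\frac m4-\frac X2)c+i(\frac m4-\frac{3X}2)s&-\frac1{2t}(B+\frac m2Y)-itZ\\[2pt]
0\oplus iZ&2\omega^2&tX(c+3is)&B+i(t^2-\frac m2)Z\\[2pt]
0\oplus G^+_{11}&h\ell m&-h\ell t\,\bar y&\gamma-(h\ell+p)(Y-iZ)
\end{array}$$}
Adding these contributions to $A^+$ gives $O$ and $R$. Next,
$$G_{11}^{-1}=(1-pX/\gamma)/h\ell=(M-A_0)_{11}-q^2t^2Y/h .$$
Since $G_{00}=(1+\ell q^2t^2m)/h$, the Schur complement of $G_{11}$ in $G$ is $(1+\eta)/h$. Block inversion gives $S'$.
\end{proof}

{\bf Removing a hexagonal layer.} For a word $\su$ in the letters $\lc$ (cubic) and $\lh$ (hexagonal), define $A(\su)$ by $A(\emptyset)=A_*$ and
$$A(\su\lc)=\bar D(M-A(\su))^{-1}D,\qquad A(\su\lh)=\bar D(M-A(\su)^\sharp)^{-1}D .$$
Set
$$\Xi_\lc(\su,\sv)=M-A(\su)-\overline{A(\sv)},\qquad\Xi_\lh(\su,\sv)=M-A(\su)-JA(\sv)J .$$
The main estimate, proved in \S\ref{s:est}, is the following.

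\begin{prop}\label{p:gain}
For all words, $\frac12S\leq M-A(\su)\leq2S$, and $\Xi_\lc,\Xi_\lh$ lie between $K/2$ and $2K$. Moreover $\langle\mathcal G\rangle\geq10^{-4}$, where
$$\mathcal G=\log\frac{\det\Xi_\lh(\su,\sv)}{\det\Xi_\lc(\su,\sv)^{1/2}\,\det\Xi_\lc(\su,\su)^{1/4}\,\det\Xi_\lc(\sv,\sv)^{1/4}} .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:det}]
For a nonempty word $\sw$, let $H_\sw$ be the matrix of \eqref{e:chain} on $|\sw|+2$ layers whose inner layers have the types $\sw$, with the first diagonal block replaced by $S$ and the last by $\bar S$. It is positive because $S>1$. Reversing all the signs amounts to applying $\sharp$, so $F(\sw)=\langle\log\det H_\sw\rangle$ depends only on $\sw$.

Let $\tilde\sv$ be the word $\sv$ read backwards. Eliminating the layers from both ends, we get
\begin{equation}\label{e:split}
F(\su\,\mathsf x\,\tilde\sv)=F_1(\su)+F_1(\sv)+\langle\log\det\Xi_{\mathsf x}(\su,\sv)\rangle,\qquad\mathsf x\in\{\lc,\lh\},
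\end{equation}
where $F_1$ collects the determinants of the pivots. The last term is uniformly bounded, since $\log\det K$ is integrable. Thus changing one letter changes $F$ by $O(1)$. Also $F(\lc^n)$ is additive up to $O(1)$, so that $F(\lc^n)=nf_1+O(1)$. For fixed $\mathbf k$ the symbol of the fcc chain is positive definite, and the two end layers change $\log\det$ by $O(1)$. Szeg\H o's limit theorem and dominated convergence give $f_1=f_0+\log2$.

Let $\hat F(\sw)=F(\sw)-f_1|\sw|-10^{-4}\lh(\sw)$, where $\lh(\sw)$ counts the letters $\lh$. By \eqref{e:split} and Proposition \ref{p:gain},
$$\hat F(\su\lh\tilde\sv)\geq\tfrac12\hat F(\su\lc\tilde\sv)+\tfrac14\hat F(\su\lc\tilde\su)+\tfrac14\hat F(\sv\lc\tilde\sv).$$
The infimum $I_j$ of $\hat F$ over the words with $\lh(\sw)\leq j$ is finite. If $\lh(\sw)=j\geq1$, write $\sw=\su\lh\tilde\sv$ with $\lh(\su)=\lfloor(j-1)/2\rfloor$. Then $\hat F(\sw)\geq\frac34I_{j-1}+\frac14I_j$. Hence $I_j\geq\min(I_{j-1},\frac34I_{j-1}+\frac14I_j)$, which forces $I_j=I_{j-1}$. Therefore, for every word,
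$$F(\sw)\geq(f_0+\log2)|\sw|+10^{-4}\lh(\sw)+I_0 .$$

Going back to the variables $\bu$ removes $\log2$ per layer. Adding a positive multiple of the identity can only increase the determinant. By polynomial approximation of the logarithm, as in \eqref{e:local}, the mean logarithm of the new determinant differs by $o(|\sw|)$ from the sum in Theorem \ref{t:det}. This proves the second assertion of the theorem, and the first follows from it.
\end{proof}

\subsection{Proof of the main estimate}\label{s:est}

We cut the range of $x$ into the $22$ intervals $[x_-,x_+]$ of Table \ref{tab:1}; the last one is $t\leq1/3$. Each interval comes with a number $w_0$, and we put
$$w=\sqrt{w_0^2+(1-w_0^2)u}\ \geq\max(w_0,\sqrt u).$$

{\bf Functions of one variable.} The functions
$$k_0,\ k_1,\ k_2,\ k_1/k_2,\ k_1-k_2,\ h,\ \delta,\ \Sigma/m,\ mq^2/\psi,\ xq(1+\ell)$$
increase with $x$, while $t,q,\gamma,h\ell,\ell,\tau,k_1/x,k_2/x$ decrease. This is read on the definitions and on the identities
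\begin{gather*}
\frac1{h\ell}=1+\frac{xk_1}2+m\Big(\frac{27}4-\frac{q^2t^2}h\Big),\qquad
\frac{xp}\gamma=\frac{9-q(1+\ell)-q^2t^2/h}{\frac12(k_1+k_2)+x(\frac92-q^2t^2/h)},\\
\frac2{xq(1+\ell)}=\frac{\psi+31}{\sqrt{\psi^2-232}}+\frac{\sqrt{(\psi+23)(\psi+31)}}{\psi-4}.
\end{gather*}
The numerical bounds on each interval are obtained by replacing these monotone functions by their least favourable endpoint values, with $(1+\nu)^{-1}\leq\chi\leq1$. We bound $xp$ by the identity above, and $x\zeta$ in the form $(2-\frac32m)xp'+x\mu-xq(1+\ell)$. In particular, on all the intervals,
\begin{equation}\label{e:crude}
\begin{gathered}
q\leq0.585,\quad\delta\leq0.577,\quad q\ell\leq p/5,\quad q\leq2.85\gamma,\quad hq\leq1,\quad\ell m\leq\tfrac29,\\
\lambda+mp'=q+\gamma\big[\chi\delta+(1-\delta)\big(1-\chi+q(1-\tfrac34m)/h\big)\big]\leq q+0.63\gamma .
\end{gathered}
\end{equation}
It follows that $0.7p\leq p'\leq p$. The constants of Table \ref{tab:1} satisfy
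\begin{align*}
\bar a^2&\geq\frac1{8k_0}\max\Big\{\frac{\lambda^2}{w_0^2k_1},\ (1-\Sigma-\tau)\frac{\lambda^2}{k_1}+\tau\frac{(q+0.63\gamma)^2}{k_2}\Big\},\\
\bar z^2&\geq\frac{\zeta^2\Sigma}{4k_1k_2+(k_1-k_2)^2\Sigma},\qquad b\geq\frac{2.07\,qt}{\sqrt{k_0k_1}},\\
r_0&\geq\frac m{4k_0}\Big[\big(p(2-\delta)-q\ell\big)\Sigma+\frac{q\ell}{w_0}\Big],\qquad r_1\geq\frac{mp'}{2k_1w_0},\\
r_2&\geq\frac1{k_2}\Big[\frac{mp'}2+\frac{\gamma\nu}m+\frac m{w_0}\Big(\frac{q\ell}4+\frac{0.34q^2}h\Big)\Big],\\
\sqrt{k_0k_2}\,r_3&\geq\frac{mp}{\sqrt{32}}\max\Big(3-\frac{0.85q}\gamma,1.2\Big)\min\Big(\sqrt\Sigma,\frac1{2w_0}\Big)\\
&\qquad+\frac{tx}4\max\Big(\frac{q\ell}{w_0},\frac{\gamma\delta^2\Sigma}m\Big),\\
\theta_0&\geq\frac1{k_0}-\frac x2+mr_0,\qquad\theta_1\geq\max\Big(\frac\gamma{k_2},\frac{\gamma'}{k_1}\Big)+mr_1,\qquad\theta_2\geq\frac{\gamma+\gamma'}{2\sqrt{k_1k_2}} .
\end{align*}
In the first eleven rows one has $\zeta>0$ and $\iota\leq3.86\,qt^2\lambda/(k_0x\zeta)$.

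\begin{table}[ht]
\footnotesize\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{c|c|rrrrrrrrr|cc}
$x_+$&$w_0$&$\bar a$&$\bar z$&$r_0$&$r_1$&$r_2$&$r_3$&$\theta_0$&$\theta_1$&$\theta_2$&$b$&$\iota$\\ \hline
.05&.76&1546&1783&3&67&85&40&5499&2358&1848&.341&.47\\
.10&.72&1462&1514&11&121&153&73&5248&2119&1610&.340&.50\\
.15&.69&1381&1266&22&162&207&100&4996&1901&1402&.335&.53\\
.20&.66&1302&1040&35&191&248&121&4744&1704&1222&.327&.58\\
.25&.65&1226&839&48&206&277&134&4491&1527&1068&.318&.64\\
.30&.63&1152&664&61&209&298&142&4237&1368&938&.305&.72\\
.35&.62&1082&514&73&206&310&145&3984&1227&829&.292&.82\\
.40&.62&1013&387&84&194&315&143&3731&1100&738&.277&.95\\
.45&.62&948&280&94&180&315&139&3478&988&663&.261&1.1\\
.50&.62&884&191&100&165&312&134&3226&888&602&.245&1.1\\
.55&.62&823&117&108&150&307&127&2975&800&551&.228&1.1\\
.60&.63&764&57&115&133&298&118&2725&720&511&.211&0\\
.65&.65&706&50&121&116&287&109&2476&649&478&.194&0\\
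.70&.67&650&85&127&101&276&100&2228&585&452&.176&0\\
.75&.69&593&114&134&88&264&90&1983&529&431&.159&0\\
.80&.73&537&138&140&74&250&83&1738&477&414&.141&0\\
.85&.78&478&159&148&62&236&73&1497&431&402&.123&0\\
.875&.86&415&164&141&48&210&62&1240&393&382&.104&0\\
.90&.91&381&173&145&43&203&55&1120&393&378&.093&0\\
.925&1&344&182&150&37&194&50&1002&392&375&.082&0\\
$\sqrt8/3$&1&332&187&153&35&188&47&881&390&370&.071&0\\
1&1&329&220&200&36&206&48&853&417&383&.061&0
\end{tabular}
\smallskip
\caption{The columns from $\bar a$ to $\theta_2$ are in units of $10^{-4}$.}\label{tab:1}
\end{table}

From now on, sizes are measured {\em relative to $K$}: a matrix $P$ is replaced by $K^{-1/2}PK^{-1/2}$, and $\|P\|$ means $\|P\|_K$. Let $a=\|O^a\|$ and $z=\|O^z\|$.

\begin{lem}\label{l:sizes}
Relative to $K$, the following bounds hold.

(a) $a\leq wx\bar a$ and $z\leq wx\bar z$.

(b) For $0\leq\alpha\leq1.14$, the matrix $\tilde R=R+\alpha S'$ satisfies $0\leq\tilde R_{00}\leq wxr_0$ and $-wxr_2\leq\tilde R_{11}\leq wxr_1$. If also $\alpha\geq0.87$, then $|\tilde R_{10}|\leq wxr_3$.

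(c) $A_0^d$ and $A_*^d$ are at most $(\theta_0\oplus\theta_1)/x$, and $\det(A_*^d)_{11}\leq\theta_2^2/m$.
\end{lem}

\begin{proof}
In this proof the matrices are those of Lemma \ref{l:exact}, before normalization.

(a) We have
\begin{equation}\label{e:az}
a^2=\frac{t^2\,c\cdot f(X/m)c}{mk_0},\qquad z^2=\frac{m\zeta^2\sigma}{4k_1k_2+(k_1-k_2)^2\sigma},
\end{equation}
where $f(\xi)=(\lambda+mp'\xi)^2/((1-\xi)k_1+\xi k_2)$ is convex. The spectral measure of $X/m$ in the vector $\sqrt8\,tc/m$ has mass $1-\sigma$ and first moment $\tau u$. Replacing $f$ by its chord gives
\begin{equation}\label{e:chord}
a^2\leq\frac m{8k_0}\big[(1-\sigma-\tau u)f(0)+\tau uf(1)\big],
\end{equation}
which is at most $m\bar a^2((1-u)w_0^2+u)$. For fixed $\zeta$, $z^2$ is concave in $u$. We bound it by its tangent at $u=1$, and use $(k_1-k_2)^2/4k_1k_2\leq0.2\leq w_0^2$.

(b) We use \eqref{e:sigma}, \eqref{e:crude}, $\omega^2\leq m|c|^2$, $K_{11}\geq xk_2$ and $K_{11}\geq k_1Y/x$. First, $\eta\leq\ell q^2m^2/5\leq0.016$ and $1.14h\eta\leq2q\ell t^2|c|^2$. This gives the bounds on $\tilde R_{00}$.

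The last two terms of $R_{11}$ are nonpositive, since $0\leq\gamma-(h\ell+p)Y\leq\gamma$ by the positivity of $\bar D(0\oplus G_{11}^+)D$. So is $S'_{11}$, because $ss^T\leq Y$ implies $\tilde s\tilde s^T\leq Y$. The upper bound on $\tilde R_{11}$ thus follows from $B\leq mY/2$.

For the lower bound, $\tr S'_{11}\geq-\frac{q^2}h\big((1+2\delta)t^2|c|^2+m\eta\big)\geq-0.29q^2m^2/h$, and $1-\chi\leq\nu u$. Also $B\geq-2\omega^2-4t^2|c|^2=-m^2/2$. The eigenvalues of $B$ are $-\omega^2\pm\omega(\omega^2+2t^2m-m^2/4)^{1/2}$. Comparing with $u=1$, we get $B\geq-\sqrt u\,m^2/2$.

Finally, with $\alpha'=\alpha/(1+\eta)\in[0.85,1.14]$,
$$\tilde R_{10}=it\big[(3p'-\alpha'qp/\gamma)X+\mu-\alpha'q\eta\big]s .$$
Here $t|Xs|=m^2\sqrt{\sigma(1-\sigma)/32}$. The coefficient of $X$ is at most $p\max(3-0.85q/\gamma,1.2)$ in absolute value, and $-\gamma\delta^2\sigma/4\leq\mu-\alpha'q\eta\leq q\ell m/4$.

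(c) The first claim follows from (b) and the blocks of $A_0$. For the second, $\tr R_{11}\leq0$, so $\tr(A_*^d)_{11}\leq\gamma+\gamma'$, while $\det K_{11}\geq mk_1k_2$.
\end{proof}

{\bf An invariant interval of matrices.} Take $\eps_\pm$ from Table \ref{tab:2} and put $\varrho_\pm=wx\eps_\pm$. Then $\varrho_+\leq0.065$ and $0\leq\varrho_+-\varrho_-\leq0.007$.

\begin{lem}\label{l:ball}
For every word, $(1+\varrho_-)^{-1}A_*\leq A(\su)\leq(1-\varrho_+)^{-1}A_*$, and $(1-\varrho_+)S\leq M-A(\su)\leq(1+\varrho_-)S$.
\end{lem}

\begin{proof}
The matrices $M$ and $S$ are fixed by $\sharp$, and inversion reverses the order. So the second pair of inequalities for $\su$ implies the first pair for $\su\lc$ and $\su\lh$. It is therefore enough to show that the first pair implies the second. This amounts to
\begin{equation}\label{e:lmi}
\varrho_\pm(M-2A_0)\mp\varrho_\pm^2(M-A_0)\mp\big(R+(1\mp\varrho_\pm)^2S'\big)\mp O\geq0 .
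\end{equation}
Normalize this matrix by $K$ and divide it by $wx$. By Lemma \ref{l:sizes}, its real diagonal blocks are at least $\pi_0$ and $\pi_1$, where
\begin{align*}
(+)\quad&\pi_j=\eps_+-\eps_+^2(x_++\theta_j)-r_j\qquad(j=0,1),\\
(-)\quad&\pi_0=\eps_-+\tfrac12w_0\eps_-^2(1+x_-),\qquad\pi_1=\eps_-+w_0\eps_-^2x_--r_2 .
\end{align*}
In the second case we used $h/k_0\geq(1+x)/2$ and $(M-A_0)_{11}\geq K_{11}$.

The block $10$ is $\mathbf a+i\mathbf a'$, with $|\mathbf a|\leq\bar a$ and $|\mathbf a'|\leq b\eps_\pm+r_3$. The imaginary part of the block $11$ is $z'\mathsf j$, with $|z'|\leq\bar z$. If $\pi_1>\bar z$, then \eqref{e:lmi} follows from the nonnegativity of the determinant
$$\pi_0(\pi_1^2-z'^2)-\pi_1(|\mathbf a|^2+|\mathbf a'|^2)+2z'\,\mathbf a\wedge\mathbf a' .$$
Up to an error of size $r_3$, the vector $\mathbf a'$ comes from $(2\mp\varrho_\pm)\varrho_\pm qt\,s$. Since $O_{10}\wedge s=t\omega(\lambda+p'|s|^2)$, this part contributes
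$$2(2\mp\varrho_\pm)\,\eps_\pm\,\frac{qt^2(\lambda+p'|s|^2)}{k_0x\zeta}\,z'^2$$
to the last term. In the first eleven rows this is at least $\iota\eps_\pm z'^2$. Let $b'=r_3$ in these rows, and $b'=b\eps_\pm+r_3$ in the others. It suffices that $\pi_1>\bar z$ and
\begin{equation}\label{e:test}
\pi_0\pi_1\geq\bar a^2+(b\eps_\pm+r_3)^2+\frac{(\pi_0-\iota\eps_\pm)_+\,\bar z^2+2\bar a\bar zb'}{\pi_1}.
\end{equation}
The tabulated numbers satisfy these inequalities for both signs. For instance, in the first row the two sides of \eqref{e:test} are $0.04648\ldots$ and $0.04604\ldots$ for the sign $+$, and $0.05188\ldots$ and $0.05165\ldots$ for the sign $-$.
\end{proof}

{\bf Averages over the wave vector.} Normalize for a moment $z_1z_2z_3=1$. The map $(z_1,z_2)\mapsto\sum z_j$ is then six-to-one, with Jacobian $3\sqrt3|\omega|$. So $(t,|\vartheta|)$ has the density $3\sqrt3\,t/(\pi^2|\omega|)$. For $t>1/3$, write $u=\cos^2\varphi$ with $0\leq\varphi\leq\pi/2$. The law becomes
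\begin{equation}\label{e:law}
\frac{3\sqrt3}{\pi^2\sqrt t}\,\frac{dt\,d\varphi}{\sqrt{1-\mathsf k^2\sin^2\varphi}},\qquad\mathsf k^2=\frac{(1-t)^3(1+3t)}{16t^3}.
\end{equation}
The probability of an interval $[t_1,t_2]$ is thus at least $\frac{3\sqrt3}\pi(\sqrt{t_2}-\sqrt{t_1})$, and at most $1.0005$ times this number if $x\leq1/2$. The last interval has probability $1/4$: this is the probability that a planar walk of three independent uniform unit steps ends in the unit disc \cite{Kl}. The column $\mathbb P$ of Table \ref{tab:2} gives upper bounds for these probabilities in the first ten rows, and lower bounds in the others.

Let $\langle\cdot\rangle_I$ be the mean conditioned on one interval. Except on the last one, \eqref{e:law} shows that the law of $u$ has a decreasing density with respect to the arcsine law. Hence
$$u_-\leq\langle u\rangle_I\leq\tfrac12,\qquad u_-:=\min_I\frac{\sqrt{1-\mathsf k^2}}{1+\sqrt{1-\mathsf k^2}} .$$
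On the last interval $\vartheta$ is unrestricted, and Jensen's inequality in $\vartheta$ gives
\begin{align*}
\langle\sigma\rangle_I&\leq\frac{12\sqrt3}\pi\int_0^{1/9}\frac{\sqrt{1-6\xi-3\xi^2}}{(1-\xi)^2}\,d\xi\\
&\leq\frac{12\sqrt3}\pi\int_0^{1/9}(1-\xi-9\xi^2-35\xi^3)\,d\xi<0.66 .
\end{align*}
By concavity, $\langle z^2\rangle_I\leq\tilde z^2$, where $\tilde z$ is obtained from \eqref{e:az} with $\sigma=\Sigma(x_+)/2$, or $\sigma=0.66$ in the last row.

We also need a lower bound $\langle a^2\rangle_I\geq\underline a^2$. Let
$$\lambda_0=q\big(1+\ell(1-\tfrac m4)\big)\leq\lambda,\qquad a_0^2\leq\min_I\frac{m\lambda_0^2}{8k_0k_1}=\min_I\frac{mq^2}\psi\,\frac{(\lambda_0/q)^2}{2k_0^2}.$$
In the last row we use $f\geq f(0)$ and take $\underline a^2\leq0.34\,a_0^2$.

In the other rows, let $\Lambda_1,\Lambda_2\geq1$ be the endpoint lower bounds for $1+mp'/\lambda_0$ and $k_1/k_2$. Replacing $\lambda$ by $\lambda_0$, and these ratios by $\Lambda_1,\Lambda_2$, decreases $f$. The chord of the new function exceeds it by a factor at most $1+\Lambda\xi(1-\xi)$, with $\Lambda=(\Lambda_1\Lambda_2-1)^2/\Lambda_2$. On the spectrum of $X/m$ we have $\xi(1-\xi)=\sigma/4$. As in \eqref{e:chord}, with $\tau$ and $\Sigma$ evaluated at $x_+$,
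$$a^2\geq a_0^2\,\frac{1+\phi u}{1+\Lambda\Sigma u/4},\qquad\phi=\tau(\Lambda_1^2\Lambda_2-1)-\Sigma .$$
The mean of $u$ with the weight $1+\phi u$ is at most its value for the arcsine law, which is $(4+3\phi)/(8+4\phi)$. By the Cauchy--Schwarz inequality we may take
$$\underline a^2\leq a_0^2\,\big(1+\min(\phi u_-,\phi/2)\big)\Big(1+\frac{\Lambda\Sigma(4+3\phi)}{16(2+\phi)}\Big)^{-1}.$$

\begin{table}[ht]
\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{c|cc|rrrr||c|cc|rrrr}
$x_+$&$\eps_+$&$\eps_-$&$\underline a$&$\tilde z$&$\Phi$&$\mathbb P$&
$x_+$&$\eps_+$&$\eps_-$&$\underline a$&$\tilde z$&$\Phi$&$\mathbb P$\\ \hline
.05&.246&.223&0&64&$-64$&11& .60&.108&.099&321&24&2.9&321\\
.10&.231&.208&0&108&$-48$&32& .65&.099&.091&324&24&3.9&375\\
.15&.217&.194&105&135&$-36$&53& .70&.092&.086&324&43&4.4&441\\
.20&.202&.180&148&148&$-26.5$&75& .75&.086&.080&319&61&4.5&525\\
.25&.187&.166&186&149&$-19$&97& .80&.079&.075&311&79&4.4&639\\
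.30&.173&.153&218&141&$-13.2$&121& .85&.072&.069&297&97&3.9&807\\
.35&.160&.142&246&128&$-8.7$&147& .875&.063&.061&292&104&4.2&496\\
.40&.148&.131&270&110&$-5.2$&174& .90&.059&.058&282&113&3.7&588\\
.45&.137&.122&288&90&$-2.6$&205& .925&.055&.054&268&122&2.9&724\\
.50&.126&.113&303&68&$-0.5$&239& $\sqrt8/3$&.054&.053&258&128&2.5&646\\
.55&.116&.105&314&46&1.4&276& 1&.058&.056&174&180&$-2.5$&2500
\end{tabular}
\smallskip
\caption{The columns $\underline a,\tilde z,\Phi,\mathbb P$ are in units of $10^{-4}$.}\label{tab:2}
\end{table}

\begin{proof}[Proof of Proposition \ref{p:gain}]
Let $A=A(\su)$ and $A'=A(\sv)$. By Lemma \ref{l:ball},
$$A=\alpha A_*+E,\qquad A'=\alpha A_*+E',\qquad\pm E,\ \pm E'\leq\varrho A_*,$$
with $1\leq\alpha\leq1.0074$ and $\varrho=0.506(\varrho_++\varrho_-)$. Put
\begin{gather*}
n_j=1-2x_+r_j-\frac{2\eps_+\theta_j}{1-x_+\eps_+}\qquad(j=0,1),\\
N_0=1+2\eps_-\theta_0,\qquad N_1=1+2x_+r_2+2\eps_-\theta_1 .
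\end{gather*}
By Lemma \ref{l:sizes}, relative to $K$,
$$M-\frac{2A_*^d}{1-\varrho_+}\geq n_0\oplus n_1,\qquad M-\frac{2A_*^d}{1+\varrho_-}\leq N_0\oplus N_1 .$$
We have $n_j\geq0.72$, $N_j\leq1.25$ and $a,z\leq0.05$. With Lemma \ref{l:ball}, this proves the first assertion of the proposition. It also shows that, for $\Xi=\Xi_\lh(\su,\sv)$, both $\frac12(\Xi+\Xi^\sharp)$ and $\mathrm{Re}\,\Xi$ lie between $n_0\oplus n_1$ and $N_0\oplus N_1$. Define
$$y_0=\frac{\|(A+A')^a\|^2}{N_0N_1},\qquad y_\bullet=\frac{\|(E-E')^\bullet\|^2}{n_0n_1}+\frac{\|(A+A')^z\|^2}{n_1^2}\quad(\bullet=a,b).$$

The matrices $\Xi$ and $\Xi_\lc(\su,\sv)$ have the same $\sharp$-invariant part. By \eqref{e:odd},
$$\log\det\Xi-\log\det\Xi_\lc(\su,\sv)\geq y_0+\log(1-y_a).$$
Next, $\mathrm{Re}\,\Xi$ is the half-sum of $\Xi_\lc(\su,\su)$ and $J\Xi_\lc(\sv,\sv)J$, and their half-difference $\Delta$ has $\Delta^a=-(A+A')^a$. Whenever $P\pm\Delta>0$,
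$$\log\det P-\tfrac12\log\det(P+\Delta)-\tfrac12\log\det(P-\Delta)\geq\|\Delta\|_P^2 .$$
Together with \eqref{e:odd} for complex conjugation, this gives
$$\log\det\Xi-\tfrac12\log\det\Xi_\lc(\su,\su)-\tfrac12\log\det\Xi_\lc(\sv,\sv)\geq y_0+\log(1-y_b).$$
Averaging the two inequalities,
\begin{equation}\label{e:gain}
\mathcal G\geq y_0+\tfrac12\log(1-y_a)+\tfrac12\log(1-y_b).
\end{equation}

We now bound the errors
\begin{gather*}
\xi_1=\tfrac12\|(E+E')^a\|,\qquad\xi_2=\tfrac12\|(E+E')^z\|,\\
\xi_3^2=\tfrac14\|(E-E')^a\|^2+\tfrac14\|(E-E')^b\|^2 .
\end{gather*}
For all $v$ we have $|v^*Ee_0|^2\leq\varrho^2(A_*)_{00}\,v^*A_*v$, and the same for $E'$. Taking $v$ real, then complex, we get
$$\xi_1^2\leq\varrho^2\theta_0\theta_1/m,\qquad\xi_1^2+\xi_3^2\leq\varrho^2\theta_0(\theta_1+x_+^2\bar z)/m .$$
The matrix $\tilde E=\frac12(E+JE'J)$ satisfies $\pm\tilde E\leq\varrho(A_*^d+A_*^z)$. Applying the two involutions, we see that $\pm(\tilde E^\bullet+\tilde E^z)\leq\varrho A_*^d$ for $\bullet=a,b$. By \eqref{e:odd} and Lemma \ref{l:sizes}(c), adding the two resulting bounds,
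$$\frac{\xi_3^2}{\theta_0\theta_1}+\frac{2\xi_2^2}{\theta_2^2}\leq\frac{2\varrho^2}m .$$
In particular, $y_a$ and $y_b$ are at most $0.061$ in the first ten rows and at most $0.003$ in the others. Set $(C_0,\varpi)=(1.05,\frac14)$ in the first ten rows and $(1.02,0)$ in the others. Then \eqref{e:gain} gives
$$\frac{\mathcal G}4\geq\frac{(a-\xi_1)_+^2}{N_0N_1}-C_0\Big[\frac{\xi_3^2}{2n_0n_1}+\frac{(z+\xi_2)^2}{n_1^2}\Big].$$

Take the mean on an interval, using Minkowski's inequality and $\langle w^2\rangle_I\leq(1+w_0^2)/2$. Combine the two bounds on $\xi_3^2$ with the weights $1-\varpi$ and $\varpi$. With
\begin{gather*}
\eps=0.506(\eps_++\eps_-)\sqrt{(1+w_0^2)/2},\\
d^2=\eps^2\theta_0\theta_1,\qquad d'^2=\eps^2\theta_0(\theta_1+x_+^2\bar z),
\end{gather*}
we find that $\langle\mathcal G\rangle_I/4$ is at least the minimum, over $0\leq\xi\leq d$ and $0\leq\xi'\leq1$, of
$$\frac{(\underline a-\xi)_+^2}{N_0N_1}-C_0\Big[\frac{(1-\varpi)(d'^2-\xi^2)+2\varpi d^2(1-\xi'^2)}{2n_0n_1}+\frac{(\tilde z+\xi'\eps\theta_2)^2}{n_1^2}\Big].$$
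This expression involves only tabulated numbers. Its minimum is reached at $\xi'=1$, and at $\xi=d$ from the tenth row on. The column $\Phi$ is a lower bound for this minimum.

In units of $10^{-8}$, the sum of the products $\Phi\,\mathbb P$ is at least $-12412$ over the first ten rows, at least $21015$ over the next eleven, and equal to $-6250$ on the last. The column $\mathbb P$ adds up to $0.9492$. So rows $11$ to $21$, where $\Phi\geq1.4\cdot10^{-4}$, carry an additional probability of at least $0.0508$, which contributes at least $711$. Altogether,
$$\langle\mathcal G\rangle\geq4\,(21015+711-12412-6250)\cdot10^{-8}>10^{-4}.\qedhere$$
\end{proof}

\end{document}
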